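\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hcentering,vcentering]{geometry}
\DeclareMathOperator{\cat}{CAT}
\DeclareMathOperator{\iso}{Isom}
\DeclareMathOperator{\prob}{Prob}
\DeclareMathOperator{\Min}{Min}
\newcommand{\bd}{\partial_\infty}
\newcommand{\R}{\mathbb{R}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title{Stationary measures and superrigidity without integrability on CAT(0) spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $G=G_1\times\dots\times G_n$ be a product of locally compact second countable groups, and let $\Gamma<G$ be a lattice. We call $\Gamma$ \emph{irreducible} if its projection to each $G_i$ is dense. Given an isometric action of $\Gamma$ on a metric space $X$, the superrigidity problem asks whether this action comes from a continuous action of $G$. For semisimple $G$ and symmetric spaces or Bruhat--Tits buildings $X$, the answer goes back to Margulis \cite{Mar}. We are interested in the case where the groups $G_i$ are arbitrary and $X$ is a proper $\cat(0)$ space.

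The fundamental result in this setting is due to N.~Monod \cite{Mon}. He proved superrigidity for uniform irreducible lattices, and for non-uniform ones that are \emph{square-integrable} and \emph{weakly cocompact}. These hypotheses come from the method, which makes $G$ act on a space of $L^2$ maps from $G/\Gamma$ to $X$. Hypotheses of this kind also appear in the work of Gelander, Karlsson and Margulis \cite{GKM} on uniformly convex targets, and in the versions of Monod's theorem given by Caprace and Monod \cite{CMa} and by Caprace and Lytchak \cite{CL}. They are known for the classical examples, but for a general irreducible lattice not even finite generation is available.

This leaves the problem of proving $\cat(0)$ superrigidity for \emph{all} irreducible lattices and, more generally, for measurable cocycles with no integrability condition. Such results are known for particular targets: negatively curved spaces (Monod and Shalom \cite{MS04}, see also \cite{BCFS}), cube complexes (Chatterji, Fern\'os and Iozzi \cite{CFI}, and see \cite{ChM} for recent work on median spaces), and algebraic groups (Bader and Furman \cite{BF20}). Each of these proofs relies on the special structure of the target. For general $\cat(0)$ spaces, Bader, Duchesne and L\'ecureux \cite{BDL} constructed boundary maps, but to our knowledge no superrigidity theorem without integrability has been obtained.

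In this paper we solve the problem for proper $\cat(0)$ spaces whose Tits boundary is finite-dimensional. This class contains every proper $\cat(0)$ space with a cocompact isometry group \cite{Kle}. By the de Rham decomposition, it is enough to consider the following situation.
\begin{itemize}
\item[$(\ast)$] $X$ is a proper $\cat(0)$ space with finite-dimensional Tits boundary. It is not a product of two spaces with more than one point each, and it is neither a point nor a line.
\end{itemize}
An action on $X$ is \emph{geometrically dense} if it fixes no point of $\bd X$ and preserves no non-empty closed convex subset other than $X$.

\begin{thm}\label{lattice thm}
Let $\Gamma$ be any irreducible lattice in $G=G_1\times\dots\times G_n$, and let $X$ satisfy $(\ast)$. Then every geometrically dense action of $\Gamma$ on $X$ extends to a continuous action of $G$, which factors through one of the $G_i$.
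\end{thm}

Reducible spaces and non-minimal actions are treated in Corollary \ref{reducible}. Theorem \ref{lattice thm} is a special case of the main result of this article, a cocycle superrigidity theorem in the sense of Zimmer. Geometric density of a cocycle is defined in Section \ref{cocycle section}.

\begin{thm}\label{cocycle thm}
Let $G=G_1\times\dots\times G_n$ act on a standard probability space $(\Omega,m)$, preserving $m$. Assume that $\prod_{j\neq i}G_j$ acts ergodically for every $i$. Let $X$ satisfy $(\ast)$. Then every geometrically dense Borel cocycle $\alpha:G\times\Omega\to\iso(X)$ is cohomologous to a continuous homomorphism $G\to\iso(X)$ that factors through one of the $G_i$.
\end{thm}

We give two applications. The first concerns commensurators. It was known for $\cat(-1)$ targets by Burger and Mozes \cite{BM}, and for $\cat(0)$ targets under cocompactness or integrability assumptions on the lattice \cite{Mon,GKM}.

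\begin{cor}\label{comm cor}
Let $\Gamma$ be any lattice in a locally compact second countable group $G$. Let $\Lambda$ be a countable dense subgroup of $G$ that contains and commensurates $\Gamma$. Suppose that $\Lambda$ has a geometrically dense action on a space $X$ satisfying $(\ast)$, and that $\Gamma$ fixes no point of $X$. Then the action extends continuously to $G$.
\end{cor}

The second concerns measure equivalence, where one has no control on the integrability of the cocycle. Monod and Shalom \cite{MS06} showed that negatively curved groups are not measure equivalent to products. The next theorem requires no negative curvature and no rank one isometry.

\begin{thm}\label{ME thm}
Let $\Lambda$ be a countable group with a properly discontinuous and geometrically dense action on a space satisfying $(\ast)$. Then $\Lambda$ is not measure equivalent to a product of two non-compact unimodular groups. In particular, it is not measure equivalent to a product of two infinite countable groups.
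\end{thm}

It follows that irreducibility of the space is a measure equivalence invariant of $\cat(0)$ groups that are not virtually abelian (Corollary \ref{ME cor}).

Our approach comes from the work of C.~Le Bars \cite{LB} on random walks with rank one isometries. He takes a stationary measure $\nu$ on the visual boundary and controls how it is placed with respect to the Tits metric, using the lower semicontinuity of that metric. In his setting, every Tits ball of radius $\pi$ is $\nu$-null. Since only the compact boundary is involved, this requires no moment condition. Without rank one isometries such balls need not be null, so we study instead the function
\[
\zeta\longmapsto-\int\cos\angle(\xi,\zeta)\,d\nu(\xi).
\]
It is bounded, lower semicontinuous and harmonic, so the set where it is minimal is invariant. If the minimum is positive, the $\nu$-average of the Busemann functions is proper, and it selects a point of $X$. We apply this to a measure that is stationary for one factor of $G$ and equivariant for the other. The selected point is then invariant under the second factor. The main work is to deal with the case where the minimum is zero.

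Several other ingredients are borrowed. Averages of Busemann functions are used by Adams and Ballmann \cite{AB} and by Kapovich, Leeb and Millson \cite{KLM}. The splitting in Lemma \ref{splitting} is due to Leeb \cite{Lee} and to Caprace and Monod \cite{CMa}. The use of metric ergodicity follows Bader and Furman \cite{BF14}, and Lemma \ref{random convex} follows an argument from \cite{DGLL}. We also note the limits of the method. Monod's theorem allows targets that are not proper or have infinite-dimensional boundary, and we do not remove integrability for those.

Section \ref{background} fixes notation and states the results that we quote. Section \ref{averages} studies averages of Busemann functions. In Section \ref{sections} we show that one of two commuting groups always has an invariant section. The results above are deduced in Section \ref{superrigidity}.

\section{Background}\label{background}

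\subsection{The boundary and the Tits metric}

Let $X$ be a proper $\cat(0)$ space with basepoint $o$. We give $\bd X$ the visual topology, which is compact and metrizable. The angular metric $\angle$ on $\bd X$ is the Tits metric truncated at $\pi$, and $\angle_x$ is the angle at $x\in X$. We write $b_\xi$ for the Busemann function of $\xi$ vanishing at $o$. We use the following standard facts \cite[II.8, II.9]{BH}, \cite[Section 3]{KLM}.
\begin{itemize}
\item[(A1)] The metric $\angle$ is complete, $\cat(1)$, and lower semicontinuous for the visual topology. Each $\angle_x$ is continuous on $\bd X\times\bd X$. If $\rho,\rho'$ are the rays from $o$ to $\zeta,\zeta'$, then $d(\rho(t),\rho'(t))/t\to2\sin(\angle(\zeta,\zeta')/2)$.
\item[(A2)] The function $b_\xi$ is convex and $1$-Lipschitz. Along the geodesic from $x$ to $y\in X\cup\bd X$, its initial slope is $-\cos\angle_x(\xi,y)$. Along a ray to $\zeta$, its asymptotic slope is $-\cos\angle(\xi,\zeta)$.
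\item[(A3)] If $\angle_x(y,\xi)+\angle_y(x,\xi)=\pi$, then the rays from $x$ and $y$ to $\xi$ bound a flat half-strip, possibly degenerate \cite[II.9.3]{BH}.
\end{itemize}

From now on the Tits boundary is assumed finite-dimensional. We use this hypothesis through the following result, applied to closed convex hulls.

\begin{thm}[Balser--Lytchak \cite{BL}]\label{BL}
In a complete finite-dimensional $\cat(1)$ space, a non-empty subset of diameter at most $\pi/2$ has circumradius less than $\pi/2$. In particular it has a unique circumcentre.
\end{thm}

\begin{Def}
For a non-empty closed set $R\subseteq\bd X$, put
\[
R^\circ=\{\zeta\in R:\ \angle(\zeta,\zeta')\le\pi/2\text{ for all }\zeta'\in R\}.
\]
We say that $R$ is \emph{centred} if $R^\circ\neq\emptyset$. The set $R^\circ$ then has diameter at most $\pi/2$, and we denote its circumcentre by $z(R)$.
\end{Def}

The assignment $R\mapsto z(R)$ is equivariant under $\iso(X)$. The next lemma is well known, see \cite{CMa}.

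\begin{lem}\label{nested}
Let $(C_k)$ be a decreasing sequence of non-empty closed convex subsets of $X$ with empty intersection. Then $R=\bigcap_k\bd C_k$ is non-empty and centred.
\end{lem}

\begin{proof}
Let $x_k$ be the projection of $o$ on $C_k$. Since $X$ is proper, $d(o,x_k)\to\infty$, and a subsequence converges to some $\zeta\in R$. Let $\zeta'\in R$. We have $d(x_k,y)\le d(o,y)$ for all $y\in C_k$, so $b_{\zeta'}(x_k)\le0$. By convexity $b_{\zeta'}\le0$ on $[o,x_k]$, hence on the ray $[o,\zeta)$. By (A2), $\angle(\zeta,\zeta')\le\pi/2$.
\end{proof}

Spaces of closed subsets of $X$ and of $\bd X$ carry their standard Borel structures. A closed-set-valued map with Borel graph is then Borel, since the sections are $\sigma$-compact \cite[Theorem 18.18]{Kec}. By (A1), the graph of $R\mapsto R^\circ$ is closed and the function $(T,\zeta)\mapsto\sup_{\xi\in T}\angle(\zeta,\xi)$ is lower semicontinuous. Hence $R\mapsto z(R)$ is Borel.

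\subsection{Cocycles}\label{cocycle section}

All groups are locally compact and second countable. Let $G$ act on $(\Omega,m)$ preserving $m$. A \emph{cocycle} is a Borel map $\alpha:G\times\Omega\to\iso(X)$ such that $\alpha(gg',\omega)=\alpha(g,g'\omega)\alpha(g',\omega)$. It is \emph{cohomologous} to the cocycle $u(g\omega)^{-1}\alpha(g,\omega)u(\omega)$, for any measurable $u:\Omega\to\iso(X)$. As usual, identities are required for each group element and almost every point.

Let $E$ be a Borel $\iso(X)$-space, $B$ a non-singular $G$-space, and $L$ a subgroup of $G$. A measurable map $f:\Omega\times B\to E$ is \emph{$L$-equivariant} if
\[
f(g\omega,gb)=\alpha(g,\omega)f(\omega,b)\qquad\text{for all }g\in L.
\]
An $L$-equivariant map $\Omega\to X$ is called an \emph{$L$-invariant section}.

\begin{Def}
The cocycle $\alpha$ is \emph{geometrically dense} if there is no $G$-equivariant map $\Omega\to\bd X$, and if every $G$-equivariant map from $\Omega$ to the non-empty closed convex subsets of $X$ is almost everywhere equal to $X$.
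\end{Def}

If $X$ is not a point and admits such a cocycle, then $X$ is unbounded. Indeed, otherwise its circumcentre would be an invariant section. So $\bd X\neq\emptyset$.

\subsection{Stationary measures and boundary theory}

For a group $L$, fix a symmetric probability measure $\mu_L$ in the Haar class. Let $(B_L,\nu_L)$ be the Poisson boundary of $(L,\mu_L)$. The measure $\nu_L$ is quasi-invariant and stationary: $\int l\nu_L\,d\mu_L(l)=\nu_L$. If $G=H\times K$, then $G$ acts on $B_H$ through $H$ and on $B_K$ through $K$. We need two properties.
\begin{itemize}
\item[(B1)] \emph{Double ergodicity} \cite{Kai}. Let $S$ be a probability measure preserving $L$-space. Every $L$-invariant measurable function on $S\times B_L\times B_L$ depends only on the first variable. This is double ergodicity with coefficients in $L^2(S)$.
\item[(B2)] \emph{Amenability} \cite{Zim78}, \cite[Section 4.3]{Zim}. If $G=H\times K$ is ergodic on $\Omega$, its action on $\Omega\times B_H\times B_K$ is ergodic and amenable. Consequently, given a $G$-equivariant map $R$ from this space to the non-empty closed subsets of $\bd X$, there is a $G$-equivariant map $\lambda$ to $\prob(\bd X)$ with $\lambda(R)=1$ almost everywhere.
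\end{itemize}

\begin{lem}\label{metric erg}
Let $S$ be a probability measure preserving $L$-space with a cocycle to $\iso(X)$. Let $E$ be a standard Borel $\iso(X)$-space with an invariant metric $\delta$ that is Borel on $E\times E$. Let $f:S\times B_L\to E$ be $L$-equivariant. Assume that for almost every $s$, almost all values of $f(s,\cdot)$ lie in a $\delta$-separable subset. Then $f$ does not depend on the second variable.
\end{lem}

\begin{proof}
By (B1), $\delta(f(s,b),f(s,b'))$ is almost everywhere equal to a function $D(s)$. If $D(s)>0$, cover the separable subset by countably many balls of radius $D(s)/3$. One of them has a preimage of positive measure in $B_L$, which is a contradiction.
\end{proof}

We will take for $E$ either $X$ itself, or $\prob(\bd X)$ with the Wasserstein metric
\[
W(\lambda,\lambda')=\inf\Big\{\int\angle\,d\kappa\ :\ \kappa\text{ is a coupling of }\lambda\text{ and }\lambda'\Big\}.
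\]
By (A1) and compactness, the infimum is attained and $W$ is lower semicontinuous, hence Borel. The measures carried by a given $\angle$-separable Borel set form a $W$-separable set, because they are $W$-limits of finitely supported measures.

\section{Averages of Busemann functions}\label{averages}

\subsection{Slopes}

For $\nu\in\prob(\bd X)$, define
\[
\beta_\nu(x)=\int b_\xi(x)\,d\nu(\xi),\qquad \sigma_\nu(\zeta)=-\int\cos\angle(\xi,\zeta)\,d\nu(\xi).
\]
The function $\beta_\nu$ is convex and $1$-Lipschitz. For $g\in\iso(X)$, the difference $\beta_{g\nu}\circ g-\beta_\nu$ is constant. By (A2), $\sigma_\nu(\zeta)$ is the asymptotic slope of $\beta_\nu$ towards $\zeta$. Thus $\sigma_\nu(\zeta)=\sup_{t>0}\beta_\nu(\rho(t))/t$, where $\rho$ is the ray from $o$ to $\zeta$, and $\sigma$ is lower semicontinuous in $(\nu,\zeta)$. Put
\[
c(\nu)=\min_{\bd X}\sigma_\nu,\qquad R(\nu)=\{\zeta\in\bd X:\sigma_\nu(\zeta)=c(\nu)\}.
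\]
The set $R(\nu)$ is non-empty and closed. Both $c$ and $R$ are Borel, $c$ is invariant, and $R$ is equivariant.

\begin{lem}\label{trichotomy}
Let $\nu\in\prob(\bd X)$.
\begin{enumerate}
\item If $c(\nu)>0$, the set $\Min\beta_\nu$ of minima of $\beta_\nu$ is non-empty and compact. Its circumcentre $p(\nu)\in X$ is a Borel equivariant function of $\nu$.
\item If $c(\nu)<0$, then $R(\nu)$ is a single point. In particular it is centred.
\item If $c(\nu)=0$ and $R(\nu)$ is not centred, then $C=\Min\beta_\nu$ is non-empty and $\bd C=R(\nu)$. Moreover $b_\xi$ is affine on $C$ for $\nu$-almost every $\xi$.
\end{enumerate}
\end{lem}

\begin{proof}
Every non-empty sublevel set of $\beta_\nu$ has boundary $\{\sigma_\nu\le0\}$. In the first case the sublevel sets are therefore compact, and (1) follows.

For (2), write $c=c(\nu)$. Suppose that $\zeta,\zeta'\in R(\nu)$ are at angle $\theta>0$. Let $\rho,\rho'$ be the rays from $o$ to these points, and let $y_t$ be the midpoint of $\rho(t)$ and $\rho'(t)$. By convexity $\beta_\nu(y_t)\le ct$, so $d(o,y_t)\ge|c|t$. By (A1) and the $\cat(0)$ inequality, $d(o,y_t)\le t\cos(\theta/2)+o(t)$. Hence $\theta<\pi$. By convexity again, any limit point $\zeta''$ of $(y_t)$ satisfies $\sigma_\nu(\zeta'')\le c/\cos(\theta/2)<c$, which is absurd.

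In case (3), all non-empty sublevel sets have boundary $R(\nu)$. By Lemma \ref{nested}, the infimum of $\beta_\nu$ is attained. Let $x,y\in C$ have midpoint $w$. The function $\xi\mapsto b_\xi(x)+b_\xi(y)-2b_\xi(w)$ is non-negative with integral zero, so it vanishes almost everywhere. Letting $x,y$ range over a countable dense subset of $C$ proves the last claim.
\end{proof}

\begin{lem}\label{separable}
Let $C\subseteq X$ be closed and convex. The set $A(C)$ of points $\xi\in\bd C$ such that $b_\xi$ is affine on $C$ is closed in the visual topology and separable for $\angle$.
\end{lem}

\begin{proof}
Closedness follows from the continuity of $\xi\mapsto b_\xi$. Fix $x\in C$ and let $\xi,\xi'\in A(C)$. The function $b_\xi$ is affine on $[x,\xi')$, so its initial and asymptotic slopes agree. By (A2), $\angle(\xi,\xi')=\angle_x(\xi,\xi')$. Since $\angle_x$ is continuous, a visually dense countable subset of $A(C)$ is also $\angle$-dense.
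\end{proof}

\subsection{Minimal convex subsets}

Let $R\subseteq\bd X$ be non-empty and closed. A closed convex set $Y$ is \emph{$R$-minimal} if it is minimal among the closed convex sets whose boundary contains $R$. Let $P(R)$ be the union of the $R$-minimal sets. We include a proof of the following lemma in the form that we need.

\begin{lem}[{\cite{Lee,CMa}}]\label{splitting}
Suppose that $R=\bd C$ for a closed convex set $C$, and that $R$ is not centred. Then $C$ contains an $R$-minimal set $Y$. The set $P(R)$ is closed and convex, and it splits as $Y\times Z$, the $R$-minimal sets being the fibres $Y\times\{z\}$. The map $R\mapsto P(R)$ is Borel and equivariant.
\end{lem}

\begin{proof}
Consider a chain of closed convex subsets of $C$ with boundary $R$. It has the same intersection as a countable subchain. This intersection is non-empty by Lemma \ref{nested}, and it contains the rays from each of its points to $R$. So Zorn's lemma gives $Y$.

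Observe that a continuous convex function on an $R$-minimal set, if it is non-increasing along rays to $R$, is constant. Indeed, its non-empty sublevel sets have boundary containing $R$. In particular, if $Y'$ and $Y''$ are $R$-minimal, then the distance to either is constant on the other. By the Sandwich Lemma \cite[II.2.12]{BH}, their convex hull is isometric to $Y'\times[0,d(Y',Y'')]$. The projection $\pi_{Y''}:Y'\to Y''$ is thus an isometry, and all slices of the hull are $R$-minimal.

The isometry $\pi_Y\pi_{Y''}\pi_{Y'}$ of $Y$ has bounded displacement, which is constant by the observation. If this constant were positive, the isometry would translate a line $\ell$. But $\ell$, $\pi_{Y'}\ell$ and $\pi_{Y''}\pi_{Y'}\ell$ are parallel lines, and the composition of the projections between three parallel lines is the identity \cite[II.2.15]{BH}. Hence $\pi_{Y''}\pi_{Y'}=\pi_{Y''}$ on $Y$.

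Let $Z$ be the set of $R$-minimal sets, with their mutual distances. We have shown that $(y,Y')\mapsto\pi_{Y'}(y)$ is an isometry from $Y\times Z$ onto the convex set $P(R)$. A limit of parallel copies of $Y$ is a parallel copy of $Y$, hence is $R$-minimal. So $P(R)$ is closed.

Finally, let $Y(x,R)$ be the closed convex hull of the rays from $x$ to $R$. It is Borel in $(x,R)$, and $1$-Lipschitz in $x$ for the Hausdorff distance. We have $x\in P(R)$ if and only if $x\in Y(y,R)$ for all $y\in Y(x,R)$. This can be tested on a countable dense set of points $y$, so it is a Borel condition.
\end{proof}

\begin{lem}\label{line}
Suppose that $X$ is $R$-minimal for some non-empty $R$, and that some Busemann function $b_\xi$ is affine on $X$. Then $X$ splits as $\R\times X'$.
\end{lem}

\begin{proof}
Let $\varphi(x)$ be the point of $[x,\xi)$ at distance $1$ from $x$. As $b_\xi$ is affine, (A2) gives $\angle_x(y,\xi)+\angle_y(x,\xi)=\pi$ for all $x\ne y$. By (A3), $\varphi$ preserves distances. Its image is closed and convex with boundary $\bd X$, so $\varphi$ is onto by minimality. Thus $\varphi$ is an isometry with constant displacement $1$, and $X$ splits off a line \cite[II.6.15]{BH}.
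\end{proof}

\subsection{Stationary families}

Let $S$ be a probability measure preserving $L$-space with a cocycle $\alpha$. A measurable map $\nu:S\to\prob(\bd X)$ is \emph{$L$-stationary} if, for almost every $s$,
\[
\nu(s)=\int_L\alpha(l,s)^{-1}\nu(ls)\,d\mu_L(l).
\]
If $\lambda:S\times B_L\to\prob(\bd X)$ is $L$-equivariant, then $\nu(s)=\int\lambda(s,b)\,d\nu_L(b)$ is $L$-stationary. Indeed, $\alpha(l,s)^{-1}\nu(ls)=\int\lambda(s,\cdot)\,d(l^{-1}\nu_L)$, and $\mu_L$ is symmetric.

The next proposition takes the place of the null-ball property of \cite{LB}. It involves only bounded functions, which is why no integrability is needed.

\begin{prop}\label{harmonic}
If $\nu$ is $L$-stationary, then $s\mapsto c(\nu(s))$ is $L$-invariant and $s\mapsto R(\nu(s))$ is $L$-equivariant.
\end{prop}

\begin{proof}
Write $c(s)$ and $R(s)$ for these maps. For almost every $s$ and all $\zeta\in\bd X$,
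\begin{equation}\label{mean}
\sigma_{\nu(s)}(\zeta)=\int_L\sigma_{\nu(ls)}\big(\alpha(l,s)\zeta\big)\,d\mu_L(l).
\end{equation}
Hence $c(s)\ge\int c(ls)\,d\mu_L(l)$. The two sides have the same integral over $S$, so they are equal almost everywhere. Expanding the square then gives
\[
\iint|c(ls)-c(s)|^2\,d\mu_L(l)\,ds=0.
\]
Now take $\zeta\in R(s)$. The integrand in \eqref{mean} is at least $c(s)$ and has mean $c(s)$. So $\alpha(l,s)\zeta\in R(ls)$ for almost every $l$. We apply this to a countable dense subset of $R(s)$. Since $R(ls)$ is closed, we get $\alpha(l,s)R(s)\subseteq R(ls)$ for almost every $(l,s)$. The map $(l,s)\mapsto(l^{-1},ls)$ preserves the measure, which gives the opposite inclusion.

The elements $l$ for which both identities hold almost everywhere form a conull subgroup of $L$. This subgroup is therefore $L$.
\end{proof}

\section{Existence of an invariant section}\label{sections}

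In this section $G=H\times K$ acts ergodically on $(\Omega,m)$ and preserves $m$. The factors need not be ergodic. We fix a space $X$ satisfying $(\ast)$ and a geometrically dense cocycle $\alpha$. By (B1), $G$ is also ergodic on $\Omega\times B_H$. Our goal is the following.

\begin{thm}\label{dichotomy}
There is an $H$-invariant section or a $K$-invariant section.
\end{thm}

It is the combination of the next two propositions.

\begin{prop}\label{step one}
There is an $H$-invariant section, or there is a $G$-equivariant map $\Omega\times B_H\to\prob(\bd X)$.
\end{prop}

\begin{proof}
Assume that neither exists. Let $\mathcal M$ be the set of $G$-equivariant maps
\[
\lambda:\Omega\times B_H\times B_K\to\prob(\bd X).
\]
It is non-empty by (B2), and it is closed under countable convex combinations. Let $S=\Omega\times B_H$. Since $K$ acts trivially on $B_H$, it preserves the probability measure $m\otimes\nu_H$ on $S$. For $\lambda\in\mathcal M$, put
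\[
\nu_\lambda(s)=\int_{B_K}\lambda(s,b')\,d\nu_K(b'),\qquad R_\lambda(s)=R(\nu_\lambda(s)).
\]
The map $\nu_\lambda$ is $H$-equivariant and $K$-stationary. By Proposition \ref{harmonic}, $R_\lambda$ is $G$-equivariant and $c(\nu_\lambda)$ is $G$-invariant. So $c(\nu_\lambda)$ is a constant $c_\lambda$.

\medskip
\textbf{First step: $c_\lambda=0$ and $R_\lambda$ is almost nowhere centred.}
If $c_\lambda>0$, then $p(\nu_\lambda):\Omega\times B_H\to X$ is $H$-equivariant. By Lemma \ref{metric erg} it depends only on $\omega$, so it is an $H$-invariant section. This is excluded.

The set where $R_\lambda$ is centred is $G$-invariant, hence null or conull. If it were conull, the Dirac mass at $z(R_\lambda)$ would be a $G$-equivariant map $S\to\prob(\bd X)$. This is excluded as well. By Lemma \ref{trichotomy}(2), it follows that $c_\lambda=0$.

\medskip
\textbf{Second step: there is a smallest $R_\lambda$.}
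By the first step, each $\sigma_{\nu_\lambda}$ is non-negative with zero set $R_\lambda$. So if $\lambda=\sum t_k\lambda_k$ with all $t_k>0$, then $R_\lambda=\bigcap R_{\lambda_k}$. Fix a countable basis $(U_j)$ of open subsets of $\bd X$, and define
\[
e(\lambda)=\sum_j2^{-j}\,(m\otimes\nu_H)\{s:R_\lambda(s)\cap U_j\neq\emptyset\}.
\]
A convex combination $\lambda_0$ of a minimizing sequence, with positive weights, attains the infimum of $e$. Put $R=R_{\lambda_0}$.

For any $\lambda\in\mathcal M$, the set attached to $(\lambda_0+\lambda)/2$ is $R\cap R_\lambda$. By minimality of $e(\lambda_0)$, this closed set almost surely meets the same $U_j$ as $R$. Hence $R\subseteq R_\lambda$ almost everywhere.

\medskip
\textbf{Third step: a measure on $R$ is $K$-equivariant.}
By (B2), there is $\lambda_1\in\mathcal M$ such that $\lambda_1(s,b')$ is carried by $R(s)$. Let $\lambda=(\lambda_0+\lambda_1)/2$, so that $R_\lambda=R$. Apply Lemma \ref{trichotomy}(3) to $\nu_\lambda(s)$. The set $C(s)=\Min\beta_{\nu_\lambda(s)}$ has boundary $R(s)$, and $b_\xi$ is affine on $C(s)$ for $\nu_\lambda(s)$-almost every $\xi$.

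Since $\nu_{\lambda_1}\le2\nu_\lambda$, it follows that for almost every $s$ and almost every $b'$, the measure $\lambda_1(s,b')$ is carried by $A(C(s))$. This set does not depend on $b'$, and it is $\angle$-separable by Lemma \ref{separable}. We can thus apply Lemma \ref{metric erg} to the group $K$ and the metric $W$. It shows that $\lambda_1$ does not depend on $b'$. So $\lambda_1$ is a $G$-equivariant map $\Omega\times B_H\to\prob(\bd X)$, a contradiction.
\end{proof}

\begin{prop}\label{step two}
If there is a $G$-equivariant map $\lambda:\Omega\times B_H\to\prob(\bd X)$, then there is a $K$-invariant section.
\end{prop}

\begin{proof}
The map $\nu(\omega)=\int\lambda(\omega,b)\,d\nu_H(b)$ is $K$-equivariant and $H$-stationary. By Proposition \ref{harmonic}, $c(\nu)$ is a constant $c$, and $R(\omega)=R(\nu(\omega))$ is $G$-equivariant. If $R$ were centred on a set of positive measure, it would be centred almost everywhere, and $z(R)$ would contradict geometric density. So $R$ is almost nowhere centred, and $c\ge0$.

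Suppose that $c=0$. By Lemma \ref{trichotomy}(3), $R(\omega)$ is the boundary of $C(\omega)=\Min\beta_{\nu(\omega)}$. By Lemma \ref{splitting}, $\omega\mapsto P(R(\omega))$ is a $G$-equivariant map to the non-empty closed convex sets. Geometric density gives $P(R(\omega))=X$ almost everywhere.

Fix such an $\omega$. Then $X=Y\times Z$, where $Y\subseteq C(\omega)$ is $R(\omega)$-minimal and in particular unbounded. By $(\ast)$, $Z$ is a point. Therefore $X=Y=C(\omega)$, and some Busemann function is affine on $X$ by Lemma \ref{trichotomy}(3). Lemma \ref{line} shows that $X$ splits off a line, which contradicts $(\ast)$.

Hence $c>0$, and $\omega\mapsto p(\nu(\omega))$ is a $K$-invariant section.
\end{proof}

\section{Superrigidity}\label{superrigidity}

\subsection{Proof of Theorems \ref{cocycle thm} and \ref{lattice thm}}We first show that a factor with an invariant section can be removed. We keep the setting of Section \ref{sections}. Let $q:\Omega\to\Omega'$ be the quotient onto the space of $H$-ergodic components. The group $K$ acts on $\Omega'$ and preserves $q_\ast m$.

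\begin{lem}\label{descent}
If there is an $H$-invariant section, then $\alpha$ is cohomologous to a cocycle of the form $((h,k),\omega)\mapsto\alpha'(k,q(\omega))$, where $\alpha':K\times\Omega'\to\iso(X)$ is geometrically dense.
\end{lem}

\begin{proof}
Let $\mathcal Z$ be the set of $H$-invariant sections. It is stable under taking midpoints. Since $H$ is normal, it is also stable under the action $(gf)(g\omega)=\alpha(g,\omega)f(\omega)$ of $G$. Choose a countable family $(f_i)$ in $\mathcal Z$ that is dense for convergence in measure and stable under midpoints.

The closure $C(\omega)$ of $\{f_i(\omega)\}$ is convex. Every $f\in\mathcal Z$ satisfies $f(\omega)\in C(\omega)$ almost everywhere, so $C$ is $G$-equivariant. By geometric density, $(f_i(\omega))$ is dense in $X$ for almost every $\omega$.

The distances $d(f_i(\omega),f_j(\omega))$ are $H$-invariant, so they are functions of $q(\omega)$. By measurable selection, we can choose for almost every $\omega'\in\Omega'$ a dense sequence $(x_i(\omega'))$ in $X$ with these mutual distances. Let $u(\omega)$ be the isometry of $X$ sending each $x_i(q(\omega))$ to $f_i(\omega)$, and put
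\[
\tilde\alpha(g,\omega)=u(g\omega)^{-1}\alpha(g,\omega)u(\omega).
\]
For $h\in H$, the isometry $\tilde\alpha(h,\omega)$ fixes every $x_i(q(\omega))$, so it is the identity. For $k\in K$, the cocycle identity applied to $hk=kh$ then gives $\tilde\alpha(k,h\omega)=\tilde\alpha(k,\omega)$. Thus $\tilde\alpha$ descends to a cocycle $\alpha'$. Equivariant maps for $\alpha'$ pull back to equivariant maps for $\tilde\alpha$, so $\alpha'$ is geometrically dense.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cocycle thm}]
We argue by induction on $n$. If $n=1$, the trivial group is ergodic, so $\Omega$ is a point. Then $\alpha$ is a measurable homomorphism, hence a continuous one.

Let $n\ge2$, $H=G_1$ and $K=G_2\times\dots\times G_n$. We apply Theorem \ref{dichotomy}. If there is a $K$-invariant section, we use Lemma \ref{descent} with the roles of $H$ and $K$ exchanged. Since $K$ is ergodic, $\alpha$ is cohomologous to a homomorphism that factors through $G_1$.

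If there is an $H$-invariant section, Lemma \ref{descent} reduces $\alpha$ to a geometrically dense cocycle of $K$ over $\Omega'$. For $i\ge2$, the group $\prod_{j\neq1,i}G_j$ is ergodic on $\Omega'$, because $\prod_{j\ne i}G_j$ is ergodic on $\Omega$. The induction hypothesis applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lattice thm}]
Let $\tau:\Gamma\to\iso(X)$ be the action, and let $\Omega=G/\Gamma$. Since $\Gamma$ projects densely to $G_i$, the group $\prod_{j\ne i}G_j$ is ergodic on $\Omega$. Choose a Borel section $s:\Omega\to G$ and put $\alpha(g,\omega)=\tau(s(g\omega)^{-1}gs(\omega))$.

As $G$ is transitive on $\Omega$, the $G$-equivariant maps $\Omega\to E$ correspond to the $\Gamma$-fixed points of $E$, and cohomology classes of cocycles correspond to conjugacy classes of homomorphisms of $\Gamma$ \cite[Section 4.2]{Zim}. So $\alpha$ is geometrically dense. By Theorem \ref{cocycle thm}, $\tau$ is conjugate to the restriction of a continuous homomorphism that factors through some $G_i$.
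\end{proof}

\begin{rem}
The line has to be excluded. The group $\mathbb Z[\sqrt2]\rtimes\{\pm1\}$ is an irreducible lattice in $\iso(\R)\times\iso(\R)$. Let $a+b\sqrt2$ act on $\R$ as the translation by $a+\pi b$, and let $-1$ act as $x\mapsto-x$. This action is geometrically dense, and it is continuous for neither factor.
\end{rem}

\subsection{Applications}

We begin with general actions. A group acting on $X$ with no fixed point at infinity has a minimal invariant closed convex subset $Y$. This subset splits as $\R^k\times Y_1\times\dots\times Y_r$, where each $Y_j$ satisfies $(\ast)$, and isometries of $Y$ preserve the splitting up to a permutation of the $Y_j$. Both facts are proved in \cite{CMa}.

\begin{cor}\label{reducible}
Let an irreducible lattice $\Gamma<G_1\times\dots\times G_n$ act on a proper $\cat(0)$ space with finite-dimensional Tits boundary, with no fixed point at infinity. With the notation above, let $\Gamma_j$ be the finite index subgroup that preserves the factor $Y_j$. Then the action of $\Gamma_j$ on $Y_j$ comes from a continuous action of an open finite index subgroup of some $G_i$.
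\end{cor}

\begin{proof}
The closures of the projections of $\Gamma_j$ are open subgroups of finite index, and $\Gamma_j$ is an irreducible lattice in their product. By Theorem \ref{lattice thm}, it is enough to check that the action on $Y_j$ is geometrically dense.

Suppose that $\Gamma_j$ preserves a proper closed convex subset of $Y_j$. Then the product of its translates and of the remaining factors is a proper $\Gamma$-invariant subset of $Y$, which is impossible. Suppose that $\Gamma_j$ fixes a point of $\bd Y_j$. Then the $\Gamma$-orbit of this point has diameter at most $\pi/2$, and $\Gamma$ fixes its circumcentre, which is also impossible.
\end{proof}

\begin{proof}[Proof of Corollary \ref{comm cor}]
We use the standard relative profinite completion. Let $L$ be the closure of the image of $\Lambda$ in the symmetric group of $\Lambda/\Gamma$, and let $U<L$ be the stabilizer of the trivial coset. The subgroup $U$ is open, and it is the closure of the image of $\Gamma$. It is compact because the $\Gamma$-orbits in $\Lambda/\Gamma$ are finite.

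Embed $\Lambda$ diagonally in $G\times L$. Then $\Lambda\cap(G\times U)=\Gamma$ and $\Lambda\cdot(G\times U)=G\times L$. So $\Lambda$ is a lattice, and it is irreducible. By Theorem \ref{lattice thm}, the action extends continuously to $G$ or to $L$. In the second case $\Gamma$ has bounded orbits, so it fixes a point of $X$.
\end{proof}

For Theorem \ref{ME thm} we need to know that geometric density passes to measure equivalence cocycles.

\begin{lem}\label{random convex}
Let $\Lambda$ have a geometrically dense action on a space $X$ satisfying $(\ast)$. Then $\Lambda$ preserves no probability measure on $\bd X$. The only $\Lambda$-invariant probability measure on the non-empty closed convex subsets of $X$ is the Dirac mass at $X$.
\end{lem}

\begin{proof}
No invariant closed subset of $\bd X$ is centred. In particular Lemma \ref{splitting} applies to $R=\bd X$. The set $P(\bd X)$ is invariant, hence equal to $X$. By $(\ast)$, $X$ is $\bd X$-minimal.

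Let $\nu\in\prob(\bd X)$ be invariant. Then $R(\nu)$ is not centred, and $c(\nu)\le0$ because $\Lambda$ fixes no point of $X$. So we are in case (3) of Lemma \ref{trichotomy}. The set $\Min\beta_\nu$ is invariant, hence equal to $X$. By Lemma \ref{line}, $X$ splits off a line, which contradicts $(\ast)$.

Now let $\theta$ be an invariant probability measure on closed convex sets, and put
\[
f(x)=\int\big(d(x,C)-d(o,C)\big)\,d\theta(C).
\]
This function is convex, $1$-Lipschitz, and invariant up to additive constants. Its non-empty sublevel sets all have the same boundary, which is invariant. By Lemma \ref{nested}, $f$ attains its infimum. Its set of minima is invariant, so $f$ is constant. As in Lemma \ref{trichotomy}(3), $d(\cdot,C)$ is then affine for $\theta$-almost every $C$.

A non-negative affine function is non-decreasing along every ray. So for $t>0$, the closed convex set $\{d(\cdot,C)\ge t\}$ is either empty or has boundary $\bd X$. It is not all of $X$, and $X$ is $\bd X$-minimal, so it is empty. Hence $C=X$.
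\end{proof}

Recall that $\Lambda$ is \emph{measure equivalent} to a unimodular group $G$ if there is a non-zero $\sigma$-finite standard measure space $\Sigma$, with commuting measure preserving actions of $\Lambda$ and $G$, such that $\Sigma\cong\Lambda\times\Omega$ as a $\Lambda$-space and $\Sigma\cong G\times Z$ as a $G$-space, with $\Omega$ and $Z$ of finite measure. The induced actions of $G$ on $\Omega$ and of $\Lambda$ on $Z$ preserve these finite measures, and they may be assumed ergodic. Measure equivalence is transitive, and a group is measure equivalent to its lattices. See \cite[Appendix A]{BFS}.

\begin{proof}[Proof of Theorem \ref{ME thm}]
Suppose that $\Sigma$ is an ergodic coupling of $\Lambda$ with $G=H\times K$, where $H$ and $K$ are non-compact. Let $\alpha:G\times\Omega\to\Lambda\to\iso(X)$ be the associated cocycle. For $L\le G$, the $L$-equivariant maps $\Omega\to E$ correspond to the maps $\Sigma\to E$ that are $\Lambda$-equivariant and $L$-invariant. For $L=G$ these are the $\Lambda$-equivariant maps $Z\to E$, and such a map yields a $\Lambda$-invariant probability measure on $E$. By Lemma \ref{random convex}, $\alpha$ is geometrically dense.

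By Theorem \ref{dichotomy}, one of the factors, say $H$, has an invariant section. This gives a map $F:\Sigma\to X$ that is $\Lambda$-equivariant and $H$-invariant. Choose a ball $D\subseteq X$ such that $F^{-1}(D)$ has positive measure. Since the action of $\Lambda$ on $X$ is properly discontinuous, $F^{-1}(D)$ meets each $\Lambda$-orbit in a uniformly bounded number of points. So it has finite measure. But $F^{-1}(D)$ is an $H$-invariant subset of $H\times K\times Z$, and $H$ has infinite Haar measure. Its measure is therefore $0$ or $\infty$, a contradiction.
\end{proof}

\begin{cor}\label{ME cor}
For $i=1,2$, let $\Gamma_i$ act properly, cocompactly and minimally on a proper $\cat(0)$ space $X_i$. Assume that $\Gamma_1$ and $\Gamma_2$ are measure equivalent and not virtually abelian. Then $X_1$ splits as a non-trivial product if and only if $X_2$ does.
\end{cor}

\begin{proof}
Suppose that $X_1$ does not split and $X_2$ does. Neither space is Euclidean, by Bieberbach's theorem. So $X_1$ satisfies $(\ast)$. Since it has no Euclidean factor, $\Gamma_1$ fixes no point of $\bd X_1$ \cite{AB,CMb}, and its action is geometrically dense.

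By the de Rham decomposition, a finite index subgroup of $\Gamma_2$ preserves a splitting $X_2=Y\times Y'$ with unbounded factors. Modulo a finite kernel, this subgroup is a cocompact lattice in $\iso(Y)\times\iso(Y')$. Both groups are non-compact and unimodular, and $\Gamma_1$ is measure equivalent to their product. This contradicts Theorem \ref{ME thm}.
\end{proof}

\begin{thebibliography}{DGLL15}

\bibitem[AB98]{AB} S.~Adams and W.~Ballmann. Amenable isometry groups of Hadamard spaces. \emph{Math. Ann.} 312 (1998).

\bibitem[BCFS22]{BCFS} U.~Bader, P.-E.~Caprace, A.~Furman and A.~Sisto. Hyperbolic actions of higher-rank lattices in rank-one factors. Preprint, 2022.

\bibitem[BDL16]{BDL} U.~Bader, B.~Duchesne and J.~L\'ecureux. Furstenberg maps for CAT(0) targets of finite telescopic dimension. \emph{Ergodic Theory Dynam. Systems} 36 (2016).

\bibitem[BF14]{BF14} U.~Bader and A.~Furman. Boundaries, rigidity of representations, and Lyapunov exponents. \emph{Proceedings of the ICM}, Seoul, 2014.

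\bibitem[BF20]{BF20} U.~Bader and A.~Furman. Super-rigidity and non-linearity for lattices in products. \emph{Compos. Math.} 156 (2020).

\bibitem[BFS13]{BFS} U.~Bader, A.~Furman and R.~Sauer. Integrable measure equivalence and rigidity of hyperbolic lattices. \emph{Invent. Math.} 194 (2013).

\bibitem[BH99]{BH} M.~Bridson and A.~Haefliger. \emph{Metric spaces of non-positive curvature}. Springer, 1999.

\bibitem[BL05]{BL} A.~Balser and A.~Lytchak. Centers of convex subsets of buildings. \emph{Ann. Global Anal. Geom.} 28 (2005).

\bibitem[BM96]{BM} M.~Burger and S.~Mozes. CAT($-1$)-spaces, divergence groups and their commensurators. \emph{J. Amer. Math. Soc.} 9 (1996).

\bibitem[CFI16]{CFI} I.~Chatterji, T.~Fern\'os and A.~Iozzi. The median class and superrigidity of actions on CAT(0) cube complexes. \emph{J. Topol.} 9 (2016).

\bibitem[ChM26]{ChM} I.~Chatterji and L.~Messaci. Median spaces with the strict separation property and superrigidity of actions. arXiv:2610.27866.

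\bibitem[CL10]{CL} P.-E.~Caprace and A.~Lytchak. At infinity of finite-dimensional CAT(0) spaces. \emph{Math. Ann.} 346 (2010).

\bibitem[CM09a]{CMa} P.-E.~Caprace and N.~Monod. Isometry groups of non-positively curved spaces: structure theory. \emph{J. Topol.} 2 (2009).

\bibitem[CM09b]{CMb} P.-E.~Caprace and N.~Monod. Isometry groups of non-positively curved spaces: discrete subgroups. \emph{J. Topol.} 2 (2009).

\bibitem[DGLL15]{DGLL} B.~Duchesne, Y.~Glasner, N.~Lazarovich and J.~L\'ecureux. Geometric density for invariant random subgroups of groups acting on CAT(0) spaces. \emph{Geom. Dedicata} 175 (2015).

\bibitem[GKM08]{GKM} T.~Gelander, A.~Karlsson and G.~Margulis. Superrigidity, generalized harmonic maps and uniformly convex spaces. \emph{Geom. Funct. Anal.} 17 (2008).

\bibitem[Kai03]{Kai} V.~Kaimanovich. Double ergodicity of the Poisson boundary and applications to bounded cohomology. \emph{Geom. Funct. Anal.} 13 (2003).

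\bibitem[Kec95]{Kec} A.~Kechris. \emph{Classical descriptive set theory}. Springer, 1995.

\bibitem[Kle99]{Kle} B.~Kleiner. The local structure of length spaces with curvature bounded above. \emph{Math. Z.} 231 (1999).

\bibitem[KLM09]{KLM} M.~Kapovich, B.~Leeb and J.~Millson. Convex functions on symmetric spaces, side lengths of polygons and the stability inequalities for weighted configurations at infinity. \emph{J. Differential Geom.} 81 (2009).

\bibitem[LB22]{LB} C.~Le Bars. Random walks and rank one isometries on CAT(0) spaces. arXiv preprint, May 2022.

\bibitem[Lee00]{Lee} B.~Leeb. A characterization of irreducible symmetric spaces and Euclidean buildings of higher rank by their asymptotic geometry. \emph{Bonner Math. Schriften} 326 (2000).

\bibitem[Mar91]{Mar} G.~Margulis. \emph{Discrete subgroups of semisimple Lie groups}. Springer, 1991.

\bibitem[Mon06]{Mon} N.~Monod. Superrigidity for irreducible lattices and geometric splitting. \emph{J. Amer. Math. Soc.} 19 (2006).

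\bibitem[MS04]{MS04} N.~Monod and Y.~Shalom. Cocycle superrigidity and bounded cohomology for negatively curved spaces. \emph{J. Differential Geom.} 67 (2004).

\bibitem[MS06]{MS06} N.~Monod and Y.~Shalom. Orbit equivalence rigidity and bounded cohomology. \emph{Ann. of Math.} 164 (2006).

\bibitem[Zim78]{Zim78} R.~Zimmer. Amenable ergodic group actions and an application to Poisson boundaries of random walks. \emph{J. Funct. Anal.} 27 (1978).

\bibitem[Zim84]{Zim} R.~Zimmer. \emph{Ergodic theory and semisimple groups}. Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
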